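\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\IMH}{\mathrm{IMH}}
\newcommand{\Lim}{\mathrm{Lim}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\Coll}{\operatorname{Coll}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\mathbb P}
\newcommand{\q}{\mathbb Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
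\newcommand{\res}{\upharpoonright}

\title{The Inner Model Hypothesis and One Woodin Cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedman's Inner Model Hypothesis asserts that every sentence true in an inner model of an outer model of $V$ is true in an inner model of $V$. Friedman, Welch and Woodin placed its consistency strength between measurable cardinals of arbitrarily high Mitchell order and a Woodin cardinal with an inaccessible above it. We show that the strength is exactly one Woodin cardinal. Every model of the hypothesis has an inner model with a Woodin cardinal, and every countable transitive model with a Woodin cardinal has an outer model satisfying the hypothesis. It follows that the hypothesis implies $\Delta^1_2$-determinacy.
\end{abstract}

\maketitle

\section{Introduction}

Friedman proposed the \emph{Inner Model Hypothesis} ($\IMH$) in \cite{Fri06} as a way of saying that the universe is as wide as it can be. It states that a parameter-free first-order sentence which holds in an inner model of some outer model of $V$ already holds in an inner model of $V$.

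Let's make this precise, following \cite{FWW}. By a \emph{model} we mean a countable transitive model of G\"odel--Bernays set theory with choice for sets. A model of $\ZFC$ is equipped with its definable classes. If $V$ and $V^*$ are models with the same ordinals, and every set and class of $V$ belongs to $V^*$, then $V^*$ is an \emph{outer model} of $V$ and $V$ is an \emph{inner model} of $V^*$.

The $\IMH$ rules out inaccessible cardinals in $V$ \cite{Fri06}, yet it produces large cardinals in inner models. Friedman, Welch and Woodin showed that it gives an inner model with measurable cardinals of arbitrarily high Mitchell order. They also obtained a model of it from a Woodin cardinal with an inaccessible above \cite[Theorems 2 and 8]{FWW}. These are still the bounds quoted in \cite{ABF}, and we know of no later improvement of either.

Their lower bound comes from a sequence of sentences $\varphi_n$ which can each be forced, but cannot all hold in inner models of one universe. Roughly, $\varphi_n$ says that for a club of cardinals $\lambda$, the map $\alpha\mapsto\otp C_\alpha$ given by the square sequence of the core model $K$ can be applied $n$ times to $\lambda$. Measures of high order can produce long closed sets of $K$-regular cardinals, and then $\varphi_n$ need not be forceable. Replacing these sentences is difficult because no parameters are allowed. We cannot name a convenient cardinal and force there. Each sentence has to act on a closed unbounded class of cardinals at once, and it will be interpreted using the core model of an inner model over which we have no control.

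Does the $\IMH$ give an inner model with a strong cardinal, or with a Woodin cardinal? Is the inaccessible needed in the upper bound? In this article, we answer these questions by determining the exact strength.

The lower bound can be raised to a Woodin cardinal.

\begin{thm}\label{th:lower}
If $V$ satisfies the $\IMH$, then $V$ has an inner model with a Woodin cardinal.
\end{thm}

The inaccessible can be removed from the upper bound.

\begin{thm}\label{th:upper}
If $V$ has an inner model with a Woodin cardinal, then some outer model of $V$ satisfies the $\IMH$.
\end{thm}

So the two hypotheses match, even as to the heights of their models.

\begin{cor}
For every countable ordinal $\alpha$, there is a model of the $\IMH$ of height $\alpha$ if and only if there is a transitive model of $\ZFC$ of height $\alpha$ with a Woodin cardinal.
\end{cor}

We also obtain a consequence for $V$ itself.

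\begin{cor}\label{cor:det}
The $\IMH$ implies lightface $\Delta^1_2$-determinacy.
\end{cor}

Our approach has parallels with the analysis of the stable core by Friedman, Gitman and M\"uller \cite{FGM}. They use class products to write a pattern at many cardinals, which an inner model then reads against a canonical model that it can rebuild. They also compare the core model of an inner model with the true $K$, using fixed points and covering. Similar steps appear when we use the scheme of \cite{FWW} to prove Theorem~\ref{th:lower}. Three patterns are used in turn. The first, in Section~\ref{sec:square}, is that of \cite{FWW}. The second, in Section~\ref{sec:principal}, shows that $V$ has a club class which behaves over $K$ like a Radin club. This club gives enough coherence between different cardinals to force the third pattern, in Section~\ref{sec:sparse}, at the successors of all its members. The final contradiction comes from the Milner--Rado paradox \cite{MR}.

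Another theme of \cite{FGM} is to iterate a small mouse until a given model becomes generic over the iterate. For Theorem~\ref{th:upper} we do this with Woodin's extender algebra, in place of the determinacy argument of \cite{FWW}.

\section{Preliminaries}\label{sec:prelim}

A \emph{club} is a closed unbounded class of ordinals, unless we say that it is a club in some ordinal. We write $\acc(C)$ for the limit points of $C$ below $\sup C$. For $Y\subseteq\nu$, ``for all large $y\in Y$'' means for all $y\in Y$ above some bound less than $\nu$. A forcing is \emph{$\mu$-distributive} if every sequence of $\mu$ many dense open subclasses has dense intersection.

We need the following known facts about class forcing.

\begin{prop}\label{prop:forcing}$\,$
\begin{itemize}
\item[(1)] Every model has an outer model of the form $L[x]$, for a real $x$, with no inaccessible cardinals.
\item[(2)] A class forcing preserves $\ZFC$ if, for arbitrarily large $\mu$, it is the product of a set forcing of size at most $\mu$ and a $\mu$-distributive forcing.
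\item[(3)] If $D$ is a club, then in some outer model every uncountable limit cardinal belongs to $D$.
\item[(4)] Suppose that $y$ is a real, $\chi$ is $\Sigma_1$, and $L[y]\models\chi(\kappa,y)$ for every infinite cardinal $\kappa$ of $L[y]$. Then there is an outer model $L[z]$, with $y\leq_T z$, such that $L[y]\models\chi(\beta,y)$ for every $z$-admissible $\beta$.
\end{itemize}
\end{prop}

Item (1) is Jensen coding \cite{BJW}, as used in \cite{Fri06,FWW}; the countably many classes can first be coded into one, as in \cite{HLR}. For (2), see \cite[Chapter 2]{Fri00}. For (3), thin out $D$ so that the successor $\alpha'$ in $D$ of each $\alpha\in D$ is a strong limit cardinal of cofinality above $\alpha$. Then force with $\Coll(\omega,\min D)$ and the Easton product of the $\Coll(\alpha^+,\alpha')$. Item (4) is David's trick \cite{David}, \cite[Chapter 7]{Fri00}, relativized to $y$.

Premice have Mitchell--Steel indexing \cite{MSt,Steel} and are $1$-small. We write $P|\gamma$ for $P$ cut at $\gamma$, and $\gen(E)$ for the natural length of an extender $E$. We use \emph{condensation} in the following form \cite[Theorem 5.1]{Steel}. If $P$ is a level of a mouse, and $\sigma:\bar P\to P$ is elementary with critical point $\rho_\omega(\bar P)$, a cardinal of $P$, then $\bar P$ is a level of $P$.

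For an iteration tree $\cT$ of limit length, let $Q(\cT)$ be the first level of $L[\cM(\cT)]$ over which $\delta(\cT)$ fails to be Woodin, if there is one. Consider the partial strategy which picks the cofinal well-founded branch whose model has $Q(\cT)$ as an initial segment. Call a countable premouse \emph{weakly iterable} if this strategy does not fail on any countable tree for which the required levels $Q(\cT)$ exist. This is a $\Pi^1_2$ property. By reflection, a weakly iterable premouse is fully iterable provided that $Q(\cT)$ exists for all trees $\cT$ on it (see \cite{Steel95}).

In the rest of this section we assume that there is no inner model with a Woodin cardinal, and state the results about $K$ that we use.

\begin{thm}[{Jensen--Steel \cite[Theorem 1.1 and Sections 3, 4, 6]{JS}}]\label{th:JS}
The core model $K$ is iterable. It is unchanged, and still iterable, after set forcing. If $\gamma\geq\omega_2$ is a successor cardinal of $K$, then $\cf(\gamma)=|\gamma|$.

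Given a cardinal $\Lambda$, let $\tau>\Lambda$ be a large enough regular cardinal, let $\mu$ be a singular strong limit cardinal of cofinality $\tau$, and let $\Omega=\mu^+$. A \emph{$\tau$-club} is the set of points of cofinality $\tau$ of a club in $\Omega$. Call an iterable premouse $W$ of height $\Omega$ \emph{good} if it has a largest cardinal, and this cardinal and all members of some $\tau$-club have non-measurable cofinality in $W$.
\begin{itemize}
\item[(1)] Any two good premice have a common iterate, by iteration maps without drops which fix every point of a $\tau$-club.
\item[(2)] There is a good $W$, the \emph{soundness witness} for $K|\Lambda$, such that $W|\Lambda=K|\Lambda$ and every element of $K|\Lambda$ is definable in $W$ from members of any given $\tau$-club.
\end{itemize}
\end{thm}

We also need three facts established in the proof of the covering lemma.

\begin{thm}[Mitchell--Schimmerling--Steel \cite{MSS,MSch}]\label{th:covering}
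Let $\nu$ be a singular cardinal and let $W$ be the soundness witness for $K|\nu^{+\omega}$. Suppose that $\theta$ is large and $X\prec H_\theta$ is countably closed, with $\nu,W\in X$, $|X|<\nu$ and $\sup(X\cap\nu)=\nu$. Let $\pi$ be the inverse of the collapse of $X$, and denote preimages under $\pi$ by bars.
\begin{itemize}
\item[(1)] In the coiteration of $W$ with $\bar W$, no extender of length below $(\bar\nu^{++})^{\bar W}$ is used on the $\bar W$-side.
\end{itemize}
Let $M$ be the first model on the $W$-side which agrees with $\bar W$ below $\bar\nu$. In the \emph{set case}, $M$ has a least initial segment $P$ such that $\rho_{m+1}(P)<\bar\nu\leq\rho_m(P)$ for some $m$, and we let $P^*=P|\rho_m(P)$. Otherwise we are in the \emph{weasel case}. Then the branch to $M$ does not drop, and we let $P^*=P=M$.
\begin{itemize}
\item[(2)] In the weasel case, the branch embedding $i:W\to M$ has a critical point $\kappa<\bar\nu$, and $i(\kappa)\geq\bar\nu$.
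\item[(3)] If $S\subseteq\bar\nu$ and $S\in P^*$, then $\bigcup_{\xi<\bar\nu}\pi(S\cap\xi)\in K$.
\end{itemize}
\end{thm}

A convenient reference is \cite[Theorem 2.1 and Lemmas 2.4--2.6]{SZh}. Item (1) is Requirement 1 there, and (2) is contained in Lemma 2.5. For (3), those lemmas lift $P$, or a mouse containing $P^*$, along $\pi$. They show that the result is an initial segment or an internal ultrapower of $W$, so its subsets of $\nu$ lie in $K$. These accounts keep a measurable cardinal in the background to supply $K$ and thick classes. As usual, we use them in the form provided by \cite[Section 5]{JS}, which removes that assumption.

Finally, $K$ has a canonical square sequence. The constructions use Jensen indexing, and they transfer by \cite{Fuchs}.

\begin{thm}[Schimmerling--Zeman \cite{SZe}, Zeman \cite{Zeman}]\label{th:square}
In $K$, there are clubs $C_\alpha\subseteq\alpha$, for the singular limit ordinals $\alpha$, such that:
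\begin{itemize}
\item[(1)] $\otp C_\alpha<\alpha$, and every $\beta\in\acc(C_\alpha)$ is singular with $C_\beta=C_\alpha\cap\beta$.
\item[(2)] If $\lambda$ is a cardinal and $\lambda<\alpha<\lambda^+$, then $C_\alpha\subseteq(\lambda,\alpha)$ and $\otp C_\alpha\leq\lambda$.
\item[(3)] One parameter-free formula defines $C_\alpha$ from $\alpha$ in every level of $K$ which satisfies $\ZFC^-$, sees that $\alpha$ is singular, and computes $|\alpha|^K$ correctly.
\end{itemize}
\end{thm}

\section{The Inner Model Hypothesis from a Woodin cardinal}\label{sec:upper}

We begin with the upper bound. The idea is to minimize $\omega_1$ among models with a Woodin cardinal. The countable levels of the resulting extender model then stay iterable in all outer models.

\begin{proof}[Proof of Theorem~\ref{th:upper}]
Among all inner models of outer models of $V$ which have a Woodin cardinal, choose $N$ with $\omega_1^N$ least. Let $V_1$ be an outer model of both $V$ and $N$. By \cite[Sections 11 and 12]{MSt}, $N$ has an inner model $M$ with the following properties. It is a $1$-small premouse with a Woodin cardinal $\delta$, we have $M|\omega_1^M\prec_{\Sigma_1}M$, and every level of $M$ projecting to $\omega$ is $\omega_1$-iterable in $N$.

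Let's first check that every level of $M$ below $\omega_1^M$ is iterable in every outer model of $V_1$. It suffices to consider a level $P$ projecting to $\omega$. It is weakly iterable in $N$, and so in the outer model by Shoenfield absoluteness. Suppose that $Q(\cT)$ did not exist for some tree $\cT$ on $P$. Then $L[\cM(\cT)]$ would have a Woodin cardinal, and the length of the first extender of $\cT$ would be an uncountable cardinal there. This length is below $\omega_1^M\leq\omega_1^N$, contradicting the choice of $N$.

Let $g\subseteq\Coll(\omega,\delta)$ be $V_1$-generic. We will show that $V_1[g]$ satisfies the $\IMH$. Suppose that $\varphi$ holds in an inner model of an outer model of $V_1[g]$. By Proposition~\ref{prop:forcing}(1), we can take the outer model to be $L[y]$ for a real $y$. It satisfies a sentence $\psi$ saying that a certain formula, with some parameter, defines an inner model of $\varphi$. It is enough to find a real $w\in M[g]$ with $L[w]\models\psi$.

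There is a club of $\lambda$ with $L_\lambda[y]\models\psi$. By Proposition~\ref{prop:forcing}(3) and (1), there is an outer model $L[y']$, with $y\leq_T y'$, all of whose uncountable limit cardinals lie in this club. Apply Proposition~\ref{prop:forcing}(4) over $L[y']$ to the following property of $\beta$:
\begin{equation}\label{eq:david}
L_\lambda[y]\models\psi\text{ for every uncountable limit cardinal $\lambda$ of }L_\beta[y'].
\end{equation}
We get an outer model $L[z]$, with $y'\leq_T z$, in which every $z$-admissible $\beta$ satisfies \eqref{eq:david}.

Now suppose that there is no $w$ as required. By reflection in $M[g]$ and the homogeneity of the collapse, some level of $M$ satisfies $\ZFC^-$ together with the following statement:
\begin{quote}
There are a Woodin cardinal $\delta$ and a limit cardinal $\lambda>\delta$ such that $\Coll(\omega,\delta)$ forces $L_\lambda[w]\models\neg\psi$ for every real $w$.
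\end{quote}
Hence so does a level $H$ below $\omega_1^M$. Since $H$ is iterable in $L[z]$, it has a countable iterate $H'$ there over which $z$ is generic for the extender algebra at the image $\delta'$ of this Woodin cardinal \cite[Theorem 7.14]{Steel}. Let $\lambda'$ be the image of the limit cardinal, and let $\beta$ be the height of $H'$.

The ordinal $\beta$ is $z$-admissible, and $\lambda'$ is an uncountable limit cardinal of $H'[z]$. So $L_{\lambda'}[y]\models\psi$ by \eqref{eq:david}. But the extender algebra has size $\delta'$, so $y$ lies in a $\Coll(\omega,\delta')$-extension of $H'$. This is a contradiction.
\end{proof}

\section{Core models of inner models}\label{sec:copies}

We turn to Theorem~\ref{th:lower}, and suppose that it fails. An outer model of a model of the $\IMH$ satisfies the $\IMH$, and the same sentences hold in inner models of the two. So by Proposition~\ref{prop:forcing}(1), we can assume the following until we reach a contradiction in Section~\ref{sec:sparse}.
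\begin{quote}
$V=L[x]$ satisfies the $\IMH$, and it has neither an inaccessible cardinal nor an inner model with a Woodin cardinal.
\end{quote}
In particular the $\GCH$ holds. Let $\Lim$ be the class of uncountable limit cardinals, all of which are singular. The letter $K$ always means $K^{L[x]}$, even in outer models. A \emph{copy of $K$} is a model $N=K^{L[r]}$, where $r$ is a real and $L[r]$ has no inaccessible cardinal. Notions defined from $K$ are marked ``over $N$'', or with a superscript, when they are defined from a copy instead.

\begin{prop}\label{prop:copy}
Every copy $N$ is iterable, and $\cf(\gamma)=|\gamma|$ for every successor cardinal $\gamma\geq\omega_2$ of $N$. In particular, $(\lambda^+)^N=\lambda^+$ for all $\lambda\in\Lim$.
\end{prop}

\begin{proof}
Let $P$ be $N=K^{L[r]}$ cut at a successor cardinal, and let $g$ be $V$-generic for collapsing $P$ to be countable. Then $P$ is weakly iterable in $L[r][g]$, and hence in $V[g]$. By the $\IMH$, $V[g]$ has no inner model with a Woodin cardinal. So $P$ is iterable in $V[g]$, and by homogeneity in $V$.

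Since $L[r]$ has no inaccessible, $r^\#$ does not exist. If $\cf(\gamma)<|\gamma|$, then by Jensen's covering lemma the same inequality holds in $L[r]$. This contradicts Theorem~\ref{th:JS} there.
\end{proof}

All further uses of the $\IMH$ go through the next proposition. Call a parameter-free first-order property $\Phi(N,D)$ of a copy $N$ and a club $D$ \emph{persistent} if it is preserved by passing to outer models and by replacing $D$ with a smaller club.

\begin{prop}\label{prop:transfer}
Suppose that $\Phi$ is persistent and some outer model has a club $D$ with $\Phi(K,D)$. Then in $V$ there is a copy $N$ with $\Phi(N,\Lim)$.
\end{prop}

\begin{proof}
Consider the sentence saying that for some real $r$, the model $L[r]$ has no inaccessible and no inner model with a Woodin cardinal, and $\Phi(K^{L[r]},\Lim)$ holds. By Proposition~\ref{prop:forcing}(3), it holds in an outer model, with $r=x$. So it holds in an inner model $V_0$ of $V$. Now use persistence and the inclusion $\Lim\subseteq\Lim^{V_0}$.
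\end{proof}

We have to bring information about copies back to $K$. For a cardinal $\nu$, let $\cF_\nu$ be the set of functions $F:\nu^{<\omega}\to\nu$ in $K$, and write $F_a(s)=F(\la a\ra^\frown s)$. Functions can be coded by their graphs, using G\"odel coding. Conversely, a sequence $\la S_a\mid a<\nu\ra$ of subsets of $\nu$ gives a function $F$, where $F_a(s)$ is the least $\xi$ such that the code of $(s,\xi)$ is in $S_a$, or $0$ if there is none. In this way the statements about functions in the next two theorems reduce to statements about sets.

\begin{thm}\label{th:embedding}
Let $N$ be a copy and $\Lambda\in\Lim$. There is $j:K|\Lambda\to N|\Lambda$, elementary from $K|\gamma$ to $N|j(\gamma)$ for each $\gamma<\Lambda$, such that the following hold for all $\nu\in\Lim\cap\Lambda$ and $\zeta<\Lambda$.
\begin{itemize}
\item[(1)] $j''\nu\subseteq\nu$.
\item[(2)] If $\zeta$ is regular in $K$, then $\sup j''\zeta$ is regular in $N$.
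\item[(3)] Every $G\in\cF_\nu^N$ has the form $j(F)_a\res\nu^{<\omega}$ with $F\in\cF_\nu$ and $a<\nu$.
\item[(4)] If $\nu$ is regular in $K$, then there is an elementary embedding of $K|\nu^+$ into $N|\nu^+$.
\end{itemize}
\end{thm}

\begin{proof}
Take $\tau$, $\mu$, $\Omega$ and $W$ as in Theorem~\ref{th:JS}. We first turn $N|\Omega$, whose largest cardinal is $\mu$, into a good premouse. If $\cf^N(\mu)$ is measurable in $N|\Omega$, take the ultrapower of $N$ by the order zero measure on it, and cut at $\Omega$. The largest cardinal is still $\mu$, and its cofinality is no longer measurable. Next, going upwards, apply once the image of the order zero measure on each measurable cardinal of $V$-cofinality $\tau$. Call the result $W'$. It has height $\Omega$, and $\mu$ is fixed. If $\alpha$ is a closure point of this iteration with $\cf(\alpha)=\tau$, then its cofinality in $W'$ is either the image of a non-measurable cardinal or one of the critical points. So $W'$ is good. Also $W'|\tau=N|\tau$.

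Every successor cardinal of $W'$ above $\tau$ has $V$-cofinality at least $\tau$. Indeed, this holds for $N$ by Proposition~\ref{prop:copy}. It is preserved at direct limits, because the maps are continuous at successor cardinals. For an ultrapower by a normal measure on $\kappa\geq\tau$, we compute as in \cite[Lemma 4]{FWW}. Let $[f]>\kappa$ be a successor cardinal of the ultrapower. Its cofinality in the previous model is $\kappa^+$ if $f$ maps into $\kappa$. Otherwise we can take $f$ to be constant or increasing, and the cofinality is the constant value or $(\sup f''\kappa)^+$. In each case it is a successor cardinal above $\tau$.

Let $i:W\to Q$ and $k:W'\to Q$ be the maps to a common iterate. They fix a $\tau$-club, so $i''(K|\Lambda)$ is contained in the range of $k$. Let $j=k^{-1}\circ i\res(K|\Lambda)$.

Let's prove (1), including the case $\nu=\Lambda$. Suppose that $\gamma<\nu$ is a successor cardinal of $K$. The map $i$ is continuous at $\gamma$, and therefore so is $j$. Thus $j(\gamma)$ is a successor cardinal of $W'$ of cofinality less than $\nu$. By Proposition~\ref{prop:copy} and the second paragraph, $j(\gamma)<\nu$. In particular, $j$ maps into $W'|\Lambda=N|\Lambda$.

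For (2), the ordinal $\sup i''\zeta$ is either $i(\zeta)$ or the critical point of an extender used on the branch. So it is regular in $Q$. It equals $\sup k''\zeta'$, where $\zeta'=\sup j''\zeta$. If $f\in W'$ singularized $\zeta'$, then $k(f)$ would singularize $\sup k''\zeta'$ in $Q$.

For (3) and (4), let
$$H=\{j(f)(a)\mid f\in K|\nu^+,\ \dom f=\nu,\ a<\nu\}\prec N|j(\nu^+),$$
and let $\sigma:\bar H\to H$ be the inverse of the collapse. The sets $j(B)\cap\nu$, for $B\subseteq\nu$ in $K$, are $\nu^+$ many distinct elements of $\bar H$. So the levels of $\bar H$ projecting to $\nu$ are cofinal in $\nu^+$. If $\sigma(\nu)=\nu$, then $\sigma$ fixes these levels. Otherwise they are levels of $N$ by condensation. Either way $\bar H|\nu^+=N|\nu^+$. Hence every $B\subseteq\nu$ in $N$ equals $\sigma(B)\cap\nu$, and so has the form $j(f)(a)\cap\nu$. This gives (3).

If $\nu$ is regular in $K$, then $H\cap j(\nu)=\nu$ by (1). So $\nu$ is the largest cardinal of $\bar H$, and $\sigma^{-1}\circ j\res(K|\nu^+)$ witnesses (4).
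\end{proof}

Next we extract a guessing principle from the covering lemma. For related uses of the covering argument, see \cite{GSS}. Let $A\in K$ be a set of ordinals. Say that $\kappa$ is \emph{$A$-strong to $\gamma$} if some total extender $E$ on the $K$-sequence has $\crit(E)=\kappa$, $\gen(E)\geq\gamma$ and $i_E(A\cap\kappa)\cap\gamma=A\cap\gamma$. Call $\lambda\in\Lim$ an \emph{$A$-cutpoint} if every $\kappa<\lambda$ fails to be $A$-strong to some $\gamma<\lambda$.

\begin{prop}\label{prop:cutpoints}
For every limit ordinal $\delta$, there are $A_\delta,Z_\delta\in K$ such that $Z_\delta$ is a club in $\delta$ and every $\lambda\in\Lim\cap\acc(Z_\delta)$ is an $A_\delta$-cutpoint.
\end{prop}

\begin{proof}
If $\delta$ is inaccessible in $K$, let $A_\delta$ witness that it is not Woodin there. Each $\kappa<\delta$ then fails to be $A_\delta$-strong to some least $\gamma(\kappa)<\delta$. Let $Z_\delta$ be the set of closure points of this function.

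If $\delta$ is singular in $K$, let $A_\delta=Z_\delta$ be a club of order type $\cf^K(\delta)$ lying above $\cf^K(\delta)$. For any critical point $\kappa<\delta$, the set $A_\delta\cap\kappa$ is bounded in $\kappa$ and so is not moved. Thus $\kappa$ is not $A_\delta$-strong past $\min(Z_\delta\setminus\kappa)$.

In the remaining cases, take a final segment of $\delta$ disjoint from $\Lim$.
\end{proof}

We fix the $K$-least such pair for each $\delta$.

\begin{thm}\label{th:guessing}
Suppose that $\nu\in\Lim$, $A\in K$, and $Y\subseteq\nu$ is an unbounded set of $A$-cutpoints with $|Y|<\nu$. Let $G^y\in\cF_y$ for $y\in Y$. Then there is $F\in\cF_\nu$ such that for all large $y\in Y$ there is $a<y$ with $G^y=F_a\res y^{<\omega}$.
\end{thm}

Note that neither $Y$ nor the sequence of the $G^y$ is assumed to be in $K$.

\begin{proof}
We can assume that $A\subseteq\nu$. Let $B_y\subseteq y$ code $G^y$, and let $\mu=|Y|^{++}$. Build $X$ as in Theorem~\ref{th:covering} as the union of an $\in$-chain of length $\mu$ of elementary substructures of size $\mu$. We arrange that $A\in X$ and that $y,B_y\in X$ for all $y\in Y$. We use the notation of that theorem. For $y\in Y$ above $\mu$, the ordinal $(\bar y^+)^{\bar W}$ is the order type of $X\cap y^+$, and so it has cofinality $\mu$. Also $\cf(\bar\nu)<\mu$.

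The models $P$ and $\bar W$ have the same bounded subsets of $\bar\nu$. All extenders used before reaching $M$ have length below $\bar\nu$. The length of the next one, if any, is a successor cardinal above $\bar\nu$ in the later models. So $M$ agrees with $\bar W$ below $(\bar\nu^+)^{\bar W}$, and $\bar A\in M$.

\begin{claim}\label{cl:overlap}
For all large $y\in Y$, no extender $E$ used on the branch to $M$ has $\crit(E)<\bar y<\gen(E)$.
\end{claim}

\begin{proof}
This is clear if the lengths of these extenders are bounded in $\bar\nu$. Otherwise $M$ is a direct limit, and $\bar A$ has a preimage in some model of the branch after the last drop. Let $E$ be used later on the branch, with critical point $\kappa$. All subsequent critical points are at least $\gen(E)$, so
$$i_E(\bar A\cap\kappa)\cap\gen(E)=\bar A\cap\gen(E).$$
Suppose that $\kappa<\bar y<\gen(E)$. By the initial segment condition and coherence, the $\bar W$-sequence contains initial segments of $E$ whose natural lengths are cofinal in $\bar y$. These make $\kappa$ $\bar A$-strong to every $\gamma<\bar y$. Applying $\pi$, we see that $y$ is not an $A$-cutpoint.
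\end{proof}

\begin{claim}\label{cl:hull}
For all large $y\in Y$, every subset of $\bar y$ in $\bar W$ has the form $z\cap\bar y$, where $z$ is as follows.
\begin{itemize}
\item In the set case, $z$ is $\Sigma_1$-definable over the $m$-th reduct of $P$ from ordinals below $\bar y$ and the standard parameter.
\item In the weasel case, $z=i(f)(s)$ with $f\in K|(\kappa^+)^K$ and $s\in\bar y^{<\omega}$, where $\kappa=\crit(i)$.
\end{itemize}
\end{claim}

\begin{proof}
If $P$ is $(m+1)$-sound, this holds once $\bar y>\rho_{m+1}(P)$. In all other cases $P=M$, and in the set case the branch drops and has final degree $m$. Let $M'$ be the first model on the branch after which all critical points are at least $\bar y$; possibly $M'=M$. For large $y$ it comes after the last drop. It has the same subsets of $\bar y$ as $M$.

By Claim~\ref{cl:overlap}, all generators used to reach $M'$ are below $\bar y$. So in the set case $M'$ is generated by $\bar y$ and its standard parameter. In the weasel case it is generated by $\bar y$ and the image of $W$. Let $z$ be the image in $M$ of the given subset of $\bar y$. In the weasel case $\bar y<i(\kappa)$, so we can replace the representing function $f$ by the function $s\mapsto f(s)\cap\kappa$ on $\kappa^{<\omega}$.
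\end{proof}

We now divide these representations into stages. In the set case, let $\rho=\rho_m(P)$. The sets of \emph{stage} $\gamma<\rho$ are those $z$ whose $\Sigma_1$-definition has a witness in the $\gamma$-th level of the reduct. In the weasel case, let $\rho=(\kappa^+)^K$. The sets of stage $\gamma$ are the $i(f)(s)$ with $f\in K|\gamma$.

For each $\gamma$, the sets of stage $\gamma$, cut at $\bar\nu$, are listed by a sequence $S^\gamma=\la S^\gamma_a\mid a<\bar\nu\ra$. In the set case $a$ codes a formula and its ordinal parameters. In the weasel case $a$ codes a pair $(\xi,s)$ with $\xi<\kappa$, and $S^\gamma_a=i(e)(\xi)(s)\cap\bar\nu$, for a fixed surjection $e:\kappa\to K|\gamma$ in $K$. Sets with parameters below $\bar y$ get indices below $\bar y$. By amenability of the reduct, the restriction of $S^\gamma$ to $\bar y\times\bar y$ is in $P$, and $S^\gamma\in P^*$ unless $\rho=\bar\nu$.

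Fix a large $y$. The subsets of $\bar y$ obtained at any one stage lie in a family of size $\bar y$ in $P$, so they appear boundedly below $(\bar y^+)^{\bar W}$. The stages increase, and by Claim~\ref{cl:hull} they exhaust the subsets of $\bar y$ in $\bar W$. It follows that $\cf(\rho)=\mu$. In particular $\rho\neq\bar\nu$.

Since $|Y|<\mu$, a single stage $\gamma$ works for all $\bar B_y$ with $y$ large. That is, $\bar B_y=S^\gamma_a\cap\bar y$ for some $a<\bar y$. By Theorem~\ref{th:covering}(3), $S^\gamma$ lifts to a sequence $S\in K$, and then $B_y=S_{\pi(a)}\cap y$.
\end{proof}

\section{Dropping along the square sequence}\label{sec:square}

The argument of \cite[Theorem 2]{FWW}, which goes back to \cite{Fri99}, no longer gives a contradiction in our setting. It does give the following.

\begin{thm}\label{th:eta}
There is a regular cardinal $\eta$ such that every club contains ordinals of cofinality $\eta$ whose cofinalities in $K$ are arbitrarily large.
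\end{thm}

\begin{proof}
For a limit ordinal $\alpha$ singular in $K$, let $t(\alpha)=\otp C_\alpha$. Let $h(\alpha)$ be the least $m$ such that the iterate $t^m(\alpha)$ is regular in $K$. The map $t$ preserves cofinalities in $K$. If $\cf(\alpha)>\omega$ and $h(\alpha)\geq m$, then by coherence $t^m$ maps a club in $\alpha$ increasingly and continuously onto a club in $t^m(\alpha)$.

Suppose that the theorem fails. Then for every regular $\eta$ there are a club $D_\eta$ and an ordinal $c_\eta$ such that $\cf^K(\alpha)\leq c_\eta$ for all $\alpha\in D_\eta$ of cofinality $\eta$. Fix $n$. Let's show that every club $E$ contains closed sets of arbitrarily large order type on which $h\geq n$.

Given an uncountable regular $\eta_0$, choose regular $\eta_0<\dots<\eta_n$ with $\eta_{l+1}>c_{\eta_l}$. Shrink $E$ so that it lies above $c_{\eta_n}$ and inside every $D_{\eta_l}$. By downward induction on $l$, we find $\alpha_l\in\acc(E)$ of cofinality $\eta_l$ with $h(\alpha_l)>n-l$. Any $\alpha_n\in\acc(E)$ of cofinality $\eta_n$ will do. Given $\alpha_{l+1}$, let $m=n-l$. Then $t^m(\alpha_{l+1})\geq\eta_{l+1}>c_{\eta_l}$. So there is $\alpha_l\in\acc(E)$ of cofinality $\eta_l$ for which $t^m(\alpha_l)$ is defined and exceeds $c_{\eta_l}$. The $K$-cofinality of this ordinal is at most $c_{\eta_l}$, so $h(\alpha_l)>m$. In the end, $h\geq n$ on a club in $\alpha_0$ contained in $E$.

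It follows in the usual way that the forcing with closed bounded subsets of $\{\alpha\mid h(\alpha)\geq n\}$ is $\mu$-distributive for all $\mu$. So some outer model has a club on which $h\geq n$. By Proposition~\ref{prop:transfer}, there is a copy $N$ with $h^N(\lambda)\geq n$ for all $\lambda\in\Lim$.

Now fix $\lambda\in\Lim$, and take such an $N$ for $n=h(\lambda)+1$. Let $j$ be given by Theorem~\ref{th:embedding} for some $\Lambda>\lambda$, and write $\hat\alpha=\sup j''\alpha$. If $\alpha\leq\lambda$ is singular in $K$, then $\hat\alpha$ is either $j(\alpha)$ or a limit point of $j(C_\alpha)=C^N_{j(\alpha)}$. So $\hat\alpha$ is singular in $N$ and $t^N(\hat\alpha)=\widehat{t(\alpha)}$. If $\alpha$ is regular in $K$, then $\hat\alpha$ is regular in $N$. Since $\hat\lambda=\lambda$, we get $h^N(\lambda)=h(\lambda)$, a contradiction.
\end{proof}

\section{A principal club of cardinals}\label{sec:principal}

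In this section all clubs are contained in $\Lim$. Say that a club $D$ is \emph{principal at} $\nu\in\acc(D)$ if for every $C\in K$ which is a club in $\nu$, all large $\lambda\in D\cap\nu$ belong to $C$. We will find a club which is principal at all its limit points.

The tool is a finite measure of how an ordinal is approached from above by functions in $K$. For $F\in\cF_\nu$ and $a<\nu$, let $F[a]$ be the topological closure in $\nu$ of $F''a^{<\omega}$. The \emph{depth} of $\lambda<\nu$ is
$$\dep_F(\lambda)=\bigl|\{\min((F[a]\cup\{\nu\})\setminus\lambda)\mid a<\lambda\}\bigr|.$$
It is finite, because the minimum does not increase with $a$.

Write $F\leq^*G$ if $F[a]\subseteq G[a]$ for all large $a<\nu$. For $\nu\in\Lim$, any $\nu$ many members of $\cF_\nu$ have a $\leq^*$-upper bound. Indeed, they lie in one level of $K$ below $\nu^+$, so they are among the $G_a$ for a single $G\in\cF_\nu$.

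Say that a set or class $d$ is \emph{$n$-deep at $\nu$} if there are $F^0\in\cF_\nu$ and $e\subseteq\nu$ of order type less than $\nu$ with the following property. Whenever $F^0\leq^*F\in\cF_\nu$, all large $\lambda\in(d\cap\nu)\setminus e$ have $\dep_F(\lambda)\geq n$.

\begin{prop}\label{prop:notdeep}
For some $n$, no outer model has a club which is $n$-deep over $K$ at all its limit points.
\end{prop}

\begin{proof}
Suppose otherwise, and fix $\nu=\aleph_\nu$ of cofinality $\omega_1$. The property in question is persistent. So for each $n$ there is a copy $N_n$ over which $\Lim$ is $n$-deep at $\nu$, with witnesses $G^n$ and $e_n$. Let $j_n$ be given by Theorem~\ref{th:embedding} for $N_n$ and some $\Lambda>\nu$.

For $F\in\cF_\nu$, let $F^{(n)}\in\cF_\nu^{N_n}$ be $j_n(F)\res\nu^{<\omega}$, with values outside $\nu$ changed to $0$. By Theorem~\ref{th:embedding}(1) and (3) and the existence of upper bounds, there is a single $F$ with $G^n\leq^*F^{(n)}$ for all $n$. Since $\cf(\nu)>\omega$ and $|\Lim\cap\nu|=\nu$, some $\lambda\in\Lim\cap\nu$ has $\dep_{F^{(n)}}(\lambda)\geq n$ for all $n$. We get a contradiction by showing that
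$$\dep_{F^{(n)}}(\lambda)\leq\dep_F(\lambda)+1.$$

Write $j=j_n$ and $G=j(F)$. Given $a<\lambda$, let $a_0$ be least with $j(a_0)\geq a$, and let $U=\lambda\cap F''a_0^{<\omega}$. Then
$$j''U\subseteq j(\lambda)\cap G''a^{<\omega}\subseteq j(U).$$
If $U$ is unbounded in $\lambda$, then so is $j''U$, and $\lambda\in G[a]$. If $U$ is bounded in $\lambda$, then so is $j(U)$, and $G[a]$ misses $[\lambda,j(\lambda))$. So the least element of $G[a]\cup\{j(\nu)\}$ which is at least $\lambda$ is either $\lambda$, or one of the values counted by $\dep_G(j(\lambda))=\dep_F(\lambda)$. Passing from $G$ to $F^{(n)}$ only replaces the values above $\nu$ by $\nu$.
\end{proof}

\begin{thm}\label{th:stationary}
Some club is principal at stationarily many of its limit points.
\end{thm}

\begin{proof}
Suppose not. We will force, for any given $n\geq1$, a club contradicting Proposition~\ref{prop:notdeep}. The first claim lets us increase the depth by one.

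\begin{claim}\label{cl:step}
There is a class $T\subseteq\Lim$, meeting every club in points of arbitrarily large cofinality, such that every club $D$ has a subclub $D'\subseteq\acc(D)$ with the following property. If $\nu\in T$ and $Y\subseteq D'\cap\nu$ is unbounded with $|Y|<\nu$, then there is $F\in\cF_\nu$ such that for all large $y\in Y$,
\begin{equation}\label{eq:step}
F''\lambda^{<\omega}\text{ meets }[\lambda,y)\text{ for unboundedly many }\lambda\in D\cap y.
\end{equation}
\end{claim}

\begin{proof}
Say that a club $D$ is \emph{cut at} $y\in\acc(D)$ if, for some $A\in K$, all large $\lambda\in D\cap y$ are $A$-cutpoints.

\smallskip
\emph{Case 1. Some club $D_0$ is cut at stationarily many points.}

Let $T$ be the class of these points. If $y\in T$, then all large members of $\acc(D_0)\cap y$ are in $T$. So $T$ meets every club in points of any given cofinality. Given $D$, let $D'\subseteq D_0\cap\acc(D)$ be a club of points at which $D$ is not principal.

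Let $\nu$ and $Y$ be given. For $y\in Y$, choose a club $C^y\in K$ in $y$ which omits unboundedly many members of $D\cap y$. A final segment of $Y$ consists of $A$-cutpoints for a single $A$. So Theorem~\ref{th:guessing} gives $F\in\cF_\nu$ such that, for all large $y\in Y$, there is $a<y$ with
$$F(a,\xi)=\min(C^y\setminus(\xi+1))\quad\text{for all }\xi<y.$$
If $\lambda\in(D\cap y)\setminus C^y$ is above $a$, then $\xi=\sup(C^y\cap\lambda)$ is below $\lambda$ and $F(a,\xi)\in[\lambda,y)$.

\smallskip
\emph{Case 2. Otherwise.}

Let $T=\Lim$, and let $D'\subseteq\acc(D)$ be a club of points at which $D$ is not cut. Given $\nu$, let $H(a)$ be the closure of $a\cup\{\nu\}$ under the operations $\delta+1\mapsto\delta$ and $(\delta,\xi)\mapsto\min(Z_\delta\setminus(\xi+1))$. There is $F\in\cF_\nu$ with $F''a^{<\omega}=H(a)\cap\nu$ for all infinite $a<\nu$.

Suppose that \eqref{eq:step} fails at some $y\in D'\cap\nu$. Then $\delta=\min(H(y)\setminus y)$ is a limit ordinal. For all large $\lambda\in D\cap y$, we have $\delta\in H(\lambda)$ and $H(\lambda)\cap\delta\subseteq\lambda$, and therefore $\lambda\in\acc(Z_\delta)$. So $A_\delta$ witnesses that $D$ is cut at $y$, a contradiction.
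\end{proof}

Fix $\eta$ as in Theorem~\ref{th:eta}. The second claim ensures that larger functions cannot undo what we gain.

\begin{claim}\label{cl:bound}
Let $\nu\in\Lim$ be above $\eta$, and let $\vartheta=\cf(\nu)$. Suppose that $c_i<y_i<\nu$ for $i<\vartheta$, where the $c_i$ are infinite and converge to $\nu$, $\cf(y_i)=\eta$ and $\cf^K(y_i)>c_i$. Then there are $b_i\in(c_i,y_i)$ such that for every $F\in\cF_\nu$, the set $F[c_i]$ misses $[b_i,y_i)$ for all large $i$.
\end{claim}

\begin{proof}
Fix a cofinal subset of size $\eta$ of each interval $(c_i,y_i)$, and consider the sequences $\vec b$ chosen from these sets. There are $\eta^\vartheta<\nu$ of them. Suppose that each has a counterexample, and let $F$ be a $\leq^*$-upper bound of the counterexamples. Every $F[c_i]\cap y_i$ is bounded in $y_i$, because $\cf^K(y_i)>c_i$. So one of our sequences $\vec b$ bounds all these sets, which contradicts the choice of its counterexample.
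\end{proof}

Let $\p$ consist of the closed bounded subsets of $\Lim$ which are $n$-deep at each of their limit points, including the maximum if it is one. Order $\p$ by end-extension. It suffices to show that $\p$ is $\mu$-distributive for every infinite $\mu$. So fix a condition $d_0$ and dense open classes $\la\Delta_i\mid i<\mu\ra$.

Let $E_n$ be a club of $y\in\acc(\Lim)$ such that every condition bounded in $y$ has an extension bounded in $y$ in each $\Delta_i$. We define clubs $E_{n-1},\dots,E_0$ in turn. Given $E_{l+1}$, let $D_l$ be the class of $\lambda\in\Lim$ such that for every $c<\lambda$ there is $y\in E_{l+1}\cap\lambda$ with $\cf(y)=\eta$ and $\cf^K(y)>c$. This is a club by Theorem~\ref{th:eta}. Let $E_l=D_l'$, as given by Claim~\ref{cl:step}.

Choose $\nu\in T\cap\acc(E_0)$, above $\eta$ and $\max d_0$, of cofinality $\vartheta>\mu$. Choose an increasing continuous sequence $\la\nu_i\mid i<\vartheta\ra$ from $\Lim\cap\acc(Z_\nu)$, cofinal in $\nu$ and lying above $\vartheta$ and $\max d_0$. We can arrange that there are $y^0_i\in E_0\cap(\nu_i,\nu_{i+1})$. Let $b^0_i=\nu_i$. In what follows we discard an initial segment of the indices $i$ finitely many times, and renumber.

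Suppose that $l<n$ and we have $b^l_i<y^l_i$ with $y^l_i\in E_l$. Apply Claim~\ref{cl:step} to the set of the $y^l_i$. We get $F^{l+1}\in\cF_\nu$ and ordinals $b^l_i<c^{l+1}_i<\lambda_i<y^l_i$ such that $\lambda_i\in D_l$ and $F^{l+1}[c^{l+1}_i]$ meets $[\lambda_i,y^l_i)$. Choose $y^{l+1}_i\in E_{l+1}\cap\lambda_i$ of cofinality $\eta$ and $K$-cofinality above $c^{l+1}_i$. Then choose $b^{l+1}_i$ by Claim~\ref{cl:bound}. In the end,
$$\nu_i<c^1_i<b^1_i<\dots<c^n_i<b^n_i<y^n_i<\dots<y^1_i<y^0_i<\nu_{i+1}.$$
Let $F^*$ be an upper bound of $F^1,\dots,F^n$. We may assume that
\begin{equation}\label{eq:meet}
F^*[c^l_i]\text{ meets }[y^l_i,y^{l-1}_i)\quad\text{for all }i<\vartheta\text{ and }1\leq l\leq n.
\end{equation}

Put $\nu_\vartheta=\nu$, and consider the following statement about a limit ordinal $k\leq\vartheta$.
\begin{quote}
$(*)_k$\quad For every $F\in\cF_{\nu_k}$, for all large $i<k$ and all $1\leq l\leq n$, the set $F[c^l_i]$ misses $[b^l_i,y^l_i)$.
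\end{quote}
We have $(*)_\vartheta$ by construction. Let's see that $(*)_k$ holds for all large limit $k<\vartheta$. Otherwise there are counterexamples $G^k\in\cF_{\nu_k}$ for unboundedly many $k$. The $\nu_k$ are $A_\nu$-cutpoints. So Theorem~\ref{th:guessing} gives $F\in\cF_\nu$ such that, for all large such $k$, we have $G^k[c]\subseteq F[c]$ for all large $c<\nu_k$. This $F$ contradicts $(*)_\vartheta$. We may therefore assume $(*)_k$ for all limit $k$.

Now build descending conditions $d_i$, for $i\leq\mu$, with $\max d_i\leq\nu_i$. To get $d_{i+1}$, add to $d_i$ a point of $\Lim\cap(b^n_i,y^n_i)$, and then extend into $\Delta_i$ while staying below $y^n_i$. At a limit $k$, let $d_k=\bigcup_{i<k}d_i\cup\{\nu_k\}$.

We must check that $d_k$ is $n$-deep at $\nu_k$. Let $e=\{\nu_i\mid i<k\}$, and let $F^0$ be $F^*\res\nu_k^{<\omega}$ with values outside $\nu_k$ changed to $0$. Suppose that $F^0\leq^*F\in\cF_{\nu_k}$. Every large $\lambda\in(d_k\cap\nu_k)\setminus e$ lies in $(b^n_i,y^n_i)$ for some large $i<k$. By \eqref{eq:meet} and $(*)_k$,
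$$y^l_i\leq\min(F[c^l_i]\setminus\lambda)<y^{l-1}_i\quad\text{for }1\leq l\leq n.$$
These $n$ values are distinct, so $\dep_F(\lambda)\geq n$. Thus $d_\mu$ is a condition below $d_0$ which lies in every $\Delta_i$.
\end{proof}

\begin{cor}\label{cor:principal}
There is a club which consists of cardinals regular in $K$ and is principal at all its limit points.
\end{cor}

\begin{proof}
Let $D$ be given by Theorem~\ref{th:stationary}. Suppose that $D$ is principal at $\nu$ and $\otp(D\cap\nu)=\nu$. Then $\nu$ is regular in $K$, since no set of smaller order type contains a final segment of $D\cap\nu$.

Let's show that $D$ is principal at all large $y\in\acc(D)\cap\nu$. Otherwise, take an unbounded set $Y$ of counterexamples of size $\cf(\nu)$, with witnessing clubs $C^y$. A final segment of $Y$ lies in $\acc(Z_\nu)$. So there is $F\in\cF_\nu$ as in Case 1 of Claim~\ref{cl:step}, and for large $y\in Y$, unboundedly many $\lambda\in D\cap y$ are not closed under $F$. But the closure points of $F$ form a club in $\nu$ belonging to $K$. This contradicts principality at $\nu$.

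So for stationarily many $\nu$ there is $b(\nu)<\nu$ such that $D$ is principal at all its limit points in $(b(\nu),\nu)$. A regressive function on a stationary class is bounded on an unbounded class. Hence $D$ is principal at all its limit points above some $b$. The club of those $\nu\in\acc(D)$ above $b$ with $\otp(D\cap\nu)=\nu$ is as required.
\end{proof}

\section{The Inner Model Hypothesis fails below a Woodin cardinal}\label{sec:sparse}

Fix a club $D$ as in Corollary~\ref{cor:principal}. Our last pattern is written at the successors of its members.

Let $\lambda$ be a cardinal. For $\lambda\leq\beta<(\lambda^+)^K$, let $R_n(\beta)$ be the set of ordinals reached from $\beta$ in at most $n$ steps of a minimal walk \cite{Tod} along the square sequence. Explicitly, put $C_{\beta+1}=\{\beta\}$, let $R_0(\beta)=R_n(\lambda)=\emptyset$, and for $\beta>\lambda$ let
$$R_{n+1}(\beta)=C_\beta\cup\bigcup_{\gamma\in C_\beta}\bigl(R_n(\gamma)\setminus\sup(C_\beta\cap\gamma)\bigr).$$
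Straightforward inductions show that this is a coherent Milner--Rado decomposition:
\begin{itemize}
\item $\bigcup_{n}R_n(\beta)=[\lambda,\beta)$;
\item $\otp R_n(\beta)\leq\lambda^n$, in the sense of ordinal exponentiation;
\item $R_n(\beta')=R_n(\beta)\cap\beta'$ whenever $\beta'\in\acc(C_\beta)$.
\end{itemize}

A closed set $q\subseteq[\lambda,(\lambda^+)^K)$ determines the intervals $[\alpha,\alpha')$, where $\alpha<\alpha'$ are consecutive members of $q$. Call $q$ \emph{$n$-sparse} if for every $\beta\in q$ which is a limit point of $q$, there is $\beta_0<\beta$ such that the intervals meeting $R_n(\beta)\setminus\beta_0$ form a set of order type less than $\lambda$.

\begin{prop}\label{prop:notsparse}
For some $n\geq1$, no outer model has, for every $\lambda\in D$, an $n$-sparse club in $(\lambda^+)^K$.
\end{prop}

\begin{proof}
Suppose otherwise, and fix $\lambda\in D$ of cofinality $\omega_1$. The property is persistent. So for each $n\geq1$ there are a copy $N_n$ and a club $E_n$ in $\lambda^+$ which is $n$-sparse over $N_n$. By Theorem~\ref{th:embedding}(4), there are elementary maps $j_n:K|\lambda^+\to N_n|\lambda^+$.

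Let $E$ be the set of points of $\bigcap_nE_n$ which are closed under all $j_n$, and choose $\beta\in E$ with $\otp(E\cap\beta)=\lambda\cdot\omega_1$. Either $j_n(\beta)=\beta$, or $\beta$ is a limit point of $j_n(C_\beta)$. By coherence, $j_n$ maps $R_n(\beta)$ into $R_n^{N_n}(\beta)$.

If $\alpha<\alpha'$ are in $E$, then $j_n(\alpha)<\alpha'\leq j_n(\alpha')$. So $j_n$ sends distinct points of $E$ into distinct intervals of $E_n$. It follows that $E\cap R_n(\beta)$ has size less than $\lambda$ above some bound below $\beta$. Since $\beta$ and $\lambda$ have uncountable cofinality, the same is true of the union $E\cap\beta$ of these sets. This contradicts the choice of $\beta$.
\end{proof}

It remains to force such clubs. For a single $\lambda$ this is easy, because $R_n(\beta)$ has long gaps in which we can extend conditions. The difficulty is to find gaps for all $\lambda$ at once. Principality lets us reflect them from one cardinal $\nu$ to a final segment of $D\cap\nu$.

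For $\nu\in D$ and $\nu\leq\alpha<\nu^+$, let $e_\alpha:\nu\to\alpha$ be the $K$-least bijection. Let $g_\alpha(\lambda)=\otp(e_\alpha{}''\lambda)$, for $\lambda\leq\nu$, be the associated canonical function.

\begin{prop}\label{prop:reflect}
Let $\nu\in D$, and let $M\prec K|\nu^+$ be a level of size $\nu$. In $K$ there is a continuous chain $\la X_\lambda\mid\lambda<\nu\ra$ of elementary substructures of $M$, of size less than $\nu$ and with union $M$, such that the following hold for all large $\lambda\in D\cap\nu$. We have $X_\lambda\cap\nu=\lambda$, and the collapse $\pi_\lambda$ maps $X_\lambda$ onto a level of $K$. For every $\alpha\in X_\lambda$ above $\nu$, writing $\bar\alpha=\pi_\lambda(\alpha)$, we have
$$\bar\alpha=g_\alpha(\lambda),\quad g_{\bar\alpha}=g_\alpha\res(\lambda+1),\quad\pi_\lambda(C_\alpha)=C_{\bar\alpha},\quad\pi_\lambda(R_n(\alpha))=R_n(\bar\alpha).$$
\end{prop}

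\begin{proof}
Take a level $M'$ projecting to $\nu$ with $M\in M'$, and let
$$X_\lambda=M\cap\Hull^{M'}(\lambda\cup\{M\}).$$
Since $\nu$ is regular in $K$, the $\lambda$ with $X_\lambda\cap\nu=\lambda$ form a club in $\nu$ belonging to $K$. It contains all large $\lambda\in D\cap\nu$. For these $\lambda$, condensation shows that the hull collapses to a level of $K$, and hence so does $X_\lambda$. The latter level satisfies $\ZFC^-$ and has largest cardinal $\lambda$. So it computes $e_{\bar\alpha}$, $C_{\bar\alpha}$ and $R_n(\bar\alpha)$ correctly.
\end{proof}

In particular, if $\alpha<\alpha'$, then $g_\alpha(\lambda)<g_{\alpha'}(\lambda)$ for all large $\lambda\in D\cap\nu$.

\begin{prop}\label{prop:dominate}
If $\nu\in D$ and $f\in\prod_{\lambda\in D\cap\nu}\lambda^+$, then there is $\alpha<\nu^+$ such that $f(\lambda)<g_\alpha(\lambda)$ for all large $\lambda\in D\cap\nu$.
\end{prop}

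\begin{proof}
We use induction on $\nu$, and we can assume that $\nu\in\acc(D)$.

First let's dominate $f$ on an unbounded set $Y\subseteq D\cap\nu$ with $|Y|<\nu$. A final segment of $Y$ consists of $A_\nu$-cutpoints. For $y\in Y$, let $G^y\in\cF_y$ code a well-order of $y$ of type at least $f(y)$, and take $F$ from Theorem~\ref{th:guessing}. Apply Proposition~\ref{prop:reflect} to a level $M$ containing $F$, and let $\alpha$ be its height. For large $y\in Y$, we have $G^y=\pi_y(F)_a$ for some $a<y$. So $G^y$ belongs to the collapse of $X_y$, and $f(y)<\otp(X_y\cap\alpha)$. By principality, $X_y\cap\alpha=e_\alpha{}''y$ for all large $y\in Y$. Hence $f(y)<g_\alpha(y)$.

Now consider all of $D\cap\nu$. By induction, for each $\lambda\in D\cap\nu$ choose $f^*(\lambda)\in[\lambda,\lambda^+)$, at least $f(\lambda)$, such that $g_{f^*(\lambda)}$ exceeds $f$ at all large points of $D\cap\lambda$. Let
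$$B_\alpha=\{\lambda\in D\cap\nu\mid g_\alpha(\lambda)\leq f(\lambda)\}.$$
By Proposition~\ref{prop:reflect}, for each $\alpha$ and all large $\lambda\in D\cap\nu$,
\begin{equation}\label{eq:closure}
\text{if }f^*(\lambda)<g_\alpha(\lambda),\text{ then $\lambda$ is not in the closure of }B_\alpha.
\end{equation}

Suppose that every $B_\alpha$ is unbounded in $\nu$. Fix an increasing cofinal sequence $\la\nu_i\mid i<\vartheta\ra$, where $\vartheta=\cf(\nu)$, and let $b_\alpha(i)=\sup(B_\alpha\cap\nu_i)$. If $\alpha<\alpha'$, then $b_{\alpha'}(i)\leq b_\alpha(i)$ for all large $i$. There must be an $\alpha$ such that for every $\alpha'>\alpha$, equality holds for all large $i$. Otherwise we could choose $(2^\vartheta)^+$ many increasing indices such that each later function is below each earlier one at some $i$. The Erd\H os--Rado theorem would then give an infinite descending sequence of ordinals.

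Fix such an $\alpha$, and let $Y\subseteq D$ be the set of nonzero values of $b_\alpha$. By the first part of the proof, there is $\alpha'>\alpha$ with $f^*(y)<g_{\alpha'}(y)$ for all large $y\in Y$. But $b_\alpha(i)=b_{\alpha'}(i)$ is in the closure of $B_{\alpha'}$ for all large $i$, contradicting \eqref{eq:closure}.
\end{proof}

Fix $n\geq1$. Let $\q$ be the class of functions $p$, with domain a subset of $D$, such that each $p(\lambda)$ is a nonempty, closed, bounded, $n$-sparse subset of $[\lambda,\lambda^+)$. A condition is extended by enlarging its domain and end-extending its values. For an interval $I$, let $\q_I$ consist of the conditions with domain contained in $I$.

\begin{thm}\label{th:distributive}
Suppose that $\mu\leq a<\nu$, where $\mu$ is an infinite cardinal and $\nu\in D$. Then $\q_{(a,\nu]}$ is $\mu$-distributive. If $\cf(\nu)>\mu$, then so is $\bigcup_{b<\nu}\q_{(a,b]}$.
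\end{thm}

\begin{proof}
We use induction on $\nu$, and treat both partial orders together. Fix a condition $p$ and dense open sets $\la\Delta_\iota\mid\iota<\mu\ra$. Fix a well-order of some large $H_\theta$, and a regular $\vartheta$ with $\mu,\cf(\nu)<\vartheta<\nu$.

\smallskip
\emph{Finding gaps at $\nu$.} Let $\la U_\xi\mid\xi<\nu^+\ra$ be a continuous chain of elementary substructures of $H_\theta$ with its well-order, each of size $\nu$. We require that $\nu+1\subseteq U_0$, that $U_0$ contains $K|\nu^+$, $D\cap\nu$, the partial order, $p$, $\vartheta$ and the sequence of dense sets, and that $\la U_\zeta\mid\zeta\leq\xi\ra\in U_{\xi+1}$.

Let $\delta_\xi=U_\xi\cap\nu^+$ and $\beta^*=\delta_{\nu^{n+1}\cdot\vartheta}$. Since $\cf(\beta^*)=\vartheta\neq\cf(\nu)$, we have $\otp C_{\beta^*}<\nu$. Let $\la\beta_k\mid k<\vartheta\ra$ enumerate the members of $\acc(C_{\beta^*})$ of the form $\delta_{\nu^{n+1}\cdot i}$. The intervals $[\delta_\zeta,\delta_{\zeta+1})$ between $\beta_k$ and $\beta_{k+1}$ form a set of order type at least $\nu^{n+1}$, while $\otp R_n(\beta^*)\leq\nu^n$. So one of them misses $R_n(\beta^*)$. Let $\zeta_k$ be the index of the first, and let $\alpha_k=\delta_{\zeta_k}$. Since $\beta_k\in R_n(\beta^*)$, we have $\beta_k<\alpha_k$.

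By coherence, $\la\alpha_i\mid i<k\ra$ is definable from $C_{\beta_k}$, $R_n(\beta_k)$ and the chain up to $\beta_k$. Therefore
\begin{equation}\label{eq:approach}
\la\alpha_i\mid i\leq k\ra\in U_{\zeta_k+1}.
\end{equation}

\smallskip
\emph{Bounding all attempts.} A \emph{plan} consists of an ordinal $b\in[a,\nu)$ and a sequence of length at most $\mu$ of pairs $(u_\iota,k_\iota)$, where $u_\iota\in\q_{(a,b]}$ and the $k_\iota<\vartheta$ increase. A plan determines descending conditions $q_\iota$ with domain above $b$, as follows.
\begin{itemize}
\item Let $q_0=p\res(b,\nu]$.
\item Given $q_\iota$, add the point $g_{\alpha_{k_\iota}}(\lambda)$ on top of $q_\iota(\lambda)$ for each $\lambda\in\dom q_\iota$. Let $q_{\iota+1}$ be the least extension of the result, with domain above $b$, such that $u_\iota\cup q_{\iota+1}\in\Delta_\iota$.
\item At limits, take the closure of the union in each coordinate.
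\end{itemize}
If a step cannot be carried out, or does not give a condition, the construction stops.

Let $\lambda\in D$ with $a,\vartheta<\lambda\leq\nu$. Since $\lambda$ is a strong limit, there are at most $\lambda$ plans with $b<\lambda$. Let $s_k(\lambda)<\lambda^+$ be the supremum of the ordinals $\max q_\iota(\lambda)$ arising from those among them in which every $k_\iota\leq k$.

By \eqref{eq:approach}, $s_k\in U_{\zeta_k+1}$. Apply Proposition~\ref{prop:dominate} inside this structure. We get $\alpha'_k$ with $\alpha_k<\alpha'_k<\delta_{\zeta_k+1}$ such that $s_k(\lambda)<g_{\alpha'_k}(\lambda)$ for $\lambda=\nu$ and for all large $\lambda\in D\cap\nu$. Thus
\begin{equation}\label{eq:gap}
\beta_k<\alpha_k<\alpha'_k<\beta_{k+1}\quad\text{and}\quad[\alpha_k,\alpha'_k)\cap R_n(\beta^*)=\emptyset.
\end{equation}

\smallskip
\emph{Reflecting the gaps.} Apply Proposition~\ref{prop:reflect} to a level $M$ containing $\beta^*$. Let $X_\nu=M$, and let $\pi_\nu$ be the identity. For each $k<\vartheta$ there is $b\in(\max(a,\vartheta),\nu)$ such that every $\lambda\in D\cap(b,\nu]$ satisfies the conclusions of that proposition, and also
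$$\beta^*,\alpha_k,\alpha'_k\in X_\lambda,\qquad\otp C_{\beta^*}<\lambda,\qquad s_k(\lambda)<\pi_\lambda(\alpha'_k).$$
Since $\vartheta>\cf(\nu)$ is regular, a single $b$ works for all $k$ in an unbounded set $J\subseteq\vartheta$. For these $\lambda$ we have $C_{\beta^*}\subseteq X_\lambda$, and $\pi_\lambda$ maps $C_{\beta^*}$ onto a closed set. So the sequence $\la\pi_\lambda(\beta_k)\mid k<\vartheta\ra$ is continuous. Let $\la k_\iota\mid\iota<\mu\ra$ list the first $\mu$ members of $J\setminus\{\min J\}$.

\smallskip
\emph{A successful plan.} Let $G\subseteq\q_{(a,b]}$ be generic and contain $p\res(a,b]$. By induction, this forcing is $\mu$-distributive. In $V[G]$, we build a plan using $b$ and the $k_\iota$, at each step choosing $u_\iota\in G$ so that $q_{\iota+1}$ exists. Every initial segment of the plan belongs to $V$, so the bounds $s_k$ apply to it. Let's verify that the construction never stops.

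At stage $\iota$ we have $\max q_\iota(\lambda)<\pi_\lambda(\alpha_{k_\iota})=g_{\alpha_{k_\iota}}(\lambda)$. For $\iota=0$ and for successor $\iota$, this follows from \eqref{eq:gap} and the bound $s_k$ for the preceding $k\in J$. For limit $\iota$ it follows from \eqref{eq:gap} and the computation below. So the new points can be added. Then a suitable $u_\iota\in G$ exists, by genericity and the density of $\Delta_\iota$. Moreover, for $\lambda\in\dom q_\iota$,
\begin{equation}\label{eq:block}
q_{\iota+1}(\lambda)\setminus q_\iota(\lambda)\subseteq[\pi_\lambda(\alpha_{k_\iota}),\pi_\lambda(\alpha'_{k_\iota})).
\end{equation}

Let $\iota\leq\mu$ be a limit, let $k=\sup_{\iota'<\iota}k_{\iota'}$, and suppose that $\lambda\in\dom q_{\iota_0}$ with $\iota_0<\iota$. By \eqref{eq:gap}, \eqref{eq:block} and continuity, the top point of $q_\iota(\lambda)$ is $\bar\beta=\pi_\lambda(\beta_k)$. We have
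$$R_n(\bar\beta)=\pi_\lambda(R_n(\beta_k))=\pi_\lambda(R_n(\beta^*))\cap\bar\beta,$$
and this set misses all the intervals in \eqref{eq:block}. So beyond $\max q_{\iota_0}(\lambda)$, an interval of $q_\iota(\lambda)$ can meet $R_n(\bar\beta)$ only if it begins at some $\max q_{\iota'}(\lambda)$. There are at most $\mu<\lambda$ such intervals. Hence $q_\iota(\lambda)$ is $n$-sparse. For the second partial order, the domain of $q_\iota$ is bounded in $\nu$ because $\cf(\nu)>\mu$.

Finally, by distributivity, some $u\in G$ extends $p\res(a,b]$ and all the $u_\iota$. Then $u\cup q_\mu$ extends $p$ and belongs to every $\Delta_\iota$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Take $n$ from Proposition~\ref{prop:notsparse}, and let $\q$ be the corresponding forcing. Let's check that $\q_{(\mu,\infty)}$ is $\mu$-distributive for every infinite cardinal $\mu$. Given a condition $p$ and $\mu$ many dense open classes, choose $\nu\in D$ of cofinality above $\mu$ such that $\bigcup_{b<\nu}\q_{(\mu,b]}$ contains $p$ and meets each of the classes in a dense set. Then apply Theorem~\ref{th:distributive}.

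For $\lambda\in D$ and $\mu=\lambda^{++}$, the forcing $\q$ is the product of $\q_{[0,\lambda]}$, which has size at most $\mu$, and $\q_{(\mu,\infty)}$. So $\q$ preserves $\ZFC$ by Proposition~\ref{prop:forcing}(2). A generic for $\q$ adds an $n$-sparse club in $(\lambda^+)^K$ for every $\lambda\in D$. This contradicts Proposition~\ref{prop:notsparse}, and so refutes the assumption made at the start of Section~\ref{sec:copies}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
Suppose that $V$ satisfies the $\IMH$, and let $N$ be an inner model with a Woodin cardinal $\delta$. If $g\subseteq\Coll(\omega,\delta)$ is $V$-generic, then $N[g]$ satisfies $\Delta^1_2$-determinacy, by a theorem of Woodin (see \cite{Neeman}). By the $\IMH$, so does an inner model $V_0$ of $V$. By Shoenfield absoluteness, two $\Sigma^1_2$ formulas which are complementary in $V$ are complementary in $V_0$. For the same reason, a winning strategy in $V_0$ for the game they define is winning in $V$.
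\end{proof}

\section{Open Questions}

The models of the $\IMH$ built in Section~\ref{sec:upper} have an inner model with a Woodin cardinal whose $\omega_1$ is as small as any outer model allows. We do not know whether this is necessary.

\begin{question}
Suppose that $V$ satisfies the $\IMH$. Can the least value of $\omega_1^N$, for inner models $N$ with a Woodin cardinal, decrease in an outer model of $V$?
\end{question}

The proof of Theorem~\ref{th:lower} passes to a model whose classes are all definable, and so it does not apply to stronger class theories as it stands.

\begin{question}
What is the strength of the version of the $\IMH$ in which $V$ and its outer models are required to satisfy Kelley--Morse set theory?
\end{question}

Finally, the genericity iteration of Section~\ref{sec:upper} gives no control over the cardinals of the inner model it produces. So it does not address the question from \cite{FWW} about the version of the hypothesis with absolute parameters.

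\begin{question}[Friedman--Welch--Woodin]
Is there a large cardinal hypothesis which yields a model of the Strong Inner Model Hypothesis?
\end{question}

\end{document}
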